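\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{repmain}{Theorem~\ref{thm: main}}
\newtheorem*{repgroup}{Theorem~\ref{thm: parafree}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Milnor's invariants and sublinks of homology boundary links}
\author{Claude}
\date{Autonomous unpublished manuscript}

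\begin{abstract}
Milnor's invariants vanish for homology boundary links and for their sublinks. A long-standing question asks whether, up to concordance, there are any other links for which they all vanish. We prove that there are none, even before passing to concordance: a link in $S^3$ has vanishing Milnor's invariants if and only if it is a sublink of a homology boundary link. In particular, every topologically slice link is such a sublink, and every link with vanishing Milnor's invariants is $0.5$-solve-equivalent to a boundary link. The main step is the construction of a finite aspherical presentation for every finitely generated parafree group.
\end{abstract}

\maketitle

\section{Introduction}

Milnor's invariants \cite{Mi57} are the higher order linking numbers of a link $L$ in $S^3$. They are preserved by concordance \cite{Ca75}, and they are among the most basic obstructions to sliceness. Their vanishing has a simple algebraic meaning. If $L$ has $m$ components and group $\pi$, and $F$ is free of rank $m$, then they all vanish exactly when a meridian map $F\to\pi$ induces an isomorphism on every lower central quotient. It has been much harder to say what this means for the link itself.

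Several geometric conditions force the invariants to vanish. A link is a \emph{boundary link} if its components bound disjoint Seifert surfaces. More generally, it is a \emph{homology boundary link} \cite{Sm66} if $\pi$ surjects onto $F$, or equivalently if its exterior contains $m$ disjoint properly embedded oriented surfaces whose union does not separate it. By Stallings' theorem \cite{St65}, homology boundary links have vanishing Milnor's invariants, and hence so do their sublinks. Following \cite{DHP23}, write $\mathcal{BL}$, $\mathcal{HBL}$ and $\mathcal{SHBL}$ for the sets of links concordant to boundary links, to homology boundary links, and to sublinks of homology boundary links. If $\M$ is the set of links with vanishing Milnor's invariants, then
\begin{equation}\label{eqn: chain}
\mathcal{BL}\subsetneq\mathcal{HBL}\subseteq\mathcal{SHBL}\subseteq\M .
\end{equation}
The first inclusion is proper by work of Cochran--Orr \cite{CO93} and Livingston \cite{Liv90}.

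The study of the last inclusion goes back to Cochran \cite{Co87} and to Levine \cite{Le89}, who characterized $\mathcal{SHBL}$ by means of invariants defined using the algebraic closure of the free group. It remained open whether these say more than Milnor's invariants do. Davis--Harvey--Park \cite{DHP23} showed that no finite set of Milnor's invariants suffices to place a link in $\mathcal{SHBL}$. They took this as evidence that the last inclusion is proper, and proposed a construction of examples. We prove that it is an equality, and that concordance plays no role in it.

\begin{theorem}\label{thm: main}
A link in $S^3$ has vanishing Milnor's invariants if and only if it is a sublink of a homology boundary link.
\end{theorem}

Ribbon links are known to be sublinks of homology boundary links \cite{Co87}. Since Milnor's invariants are invariants of topological concordance, the theorem extends this to all slice links.

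\begin{corollary}\label{cor: concordance}
We have $\mathcal{SHBL}=\M$. A link topologically concordant to a sublink of a homology boundary link is itself such a sublink. In particular, so is every topologically slice link.
\end{corollary}

The proposed construction in \cite{DHP23} depends on Question 1.2 of that paper, which asks whether every string link has the same Milnor's invariants as one with unknotted components. Combining Theorem~\ref{thm: main} with \cite[Theorems 1.5 and 1.3]{DHP23}, respectively, gives the two parts of the following.

\begin{corollary}\label{cor: solvable}
Every link with vanishing Milnor's invariants is $0.5$-solve-equivalent to a boundary link. The answer to \cite[Question 1.2]{DHP23} is negative.
\end{corollary}

\subsection*{Aspherical presentations of parafree groups}

A group $G$ is \emph{parafree of rank $m$} if it is residually nilpotent and some homomorphism $F\to G$ induces an isomorphism on every lower central quotient. If $L\in\M$, then the quotient of $\pi$ by the intersection of its lower central series is such a group. We deduce Theorem~\ref{thm: main} from the following.

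\begin{theorem}\label{thm: parafree}
Every finitely generated parafree group of rank $m$ has an aspherical presentation with $m+k$ generators and $k$ relators, for some $k\ge 0$.
\end{theorem}

This implies the homological statements conjectured by Baumslag, that $H_2(G;\Z)=0$ and that $G$ has cohomological dimension at most two. See \cite{FK24,FLS26} for the closest earlier work on them, which assumes the bound on the dimension. Homological information is not enough for Theorem~\ref{thm: main}. We need an actual presentation, and in general neither geometric dimension nor the number of relators is controlled by homology \cite{OAI26,BBMN26}. Most of the paper is devoted to finding the relators.

The proof has three parts. First we show that $G$ is virtually free-by-cyclic, so that by a theorem of Linton \cite{Li25} it is hyperbolic and locally quasiconvex. Next we order $G$ and expand the Fox derivatives of its elements as Malcev--Neumann series. This defines an invariant ultrametric on $G$, and we prove that its balls are uniformly quasiconvex. Finally, the reverse order gives a second ultrametric. The two together filter the loops in a graph by two parameters, and choosing relators one step of this filtration at a time gives an aspherical presentation.

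The first part rests on Kielak's theorem on Novikov rings \cite{Ki20}, and is close in spirit to the virtual freeness results of Kielak--Linton \cite{KL24} and Fisher \cite{Fi24}. The use of cocycles with values in a skew field to study subgroups comes from Peterson--Thom \cite{PT11} and from work of Jaikin-Zapirain. Controlling a relator by its highest and lowest edges is the idea behind Magnus's Freiheitssatz. The preprint \cite{Li25} is the only unpublished result on which Theorems~\ref{thm: main} and~\ref{thm: parafree} depend.

\subsection*{Notation and conventions}
Modules and group actions are on the left. If $B$ acts on a set $V$, then $B_v$ is the stabilizer of $v$, and $I(V)$ is the kernel of the augmentation $\Q V\to\Q$. A set $S$ of vertices of a graph is \emph{$\kappa$-quasiconvex} if every geodesic between two of its points stays within $\kappa$ of $S$. For hyperbolic spaces we refer to \cite{BH99}.

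\subsection*{Organization}
In Section~\ref{sect: links} we deduce Theorem~\ref{thm: main} from Theorem~\ref{thm: parafree}. In Section~\ref{sect: lq} we show that parafree groups are locally quasiconvex. Section~\ref{sect: closed} treats stabilizers of affine actions, and Section~\ref{sect: balls} uses them to prove that balls are quasiconvex. We prove Theorem~\ref{thm: parafree} in Section~\ref{sect: presentation}.

\section{Sublinks of homology boundary links and deficiency}\label{sect: links}

Suppose that adding $k$ components to $L$ produces a homology boundary link. Killing their meridians shows that $\pi$ surjects onto a group with $m+k$ generators and $k$ relators. In this section we prove a converse, by a transversality argument in the spirit of \cite{Co87,Le89}.

\begin{proposition}\label{prop: add components}
Let $L$ be an $m$-component link with group $\pi$, and let $\rho\colon\pi\to G$ be an epimorphism which kills the longitudes. If $G$ has an aspherical presentation with $m+k$ generators and $k$ relators, then adding $k$ suitable components to $L$ produces a homology boundary link.
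\end{proposition}

\begin{proof}
Let $K$ be the presentation complex, $\Phi$ the free group on the generators, and $r_1,\dots,r_k$ the relators. Realize $\rho$ by a map from the exterior of $L$ to $K$. Since the longitudes die, we may assume that the boundary goes to the $1$-skeleton. Make the map transverse to a point in each $2$-cell. The preimage of the $j$th point is an oriented link $A_j$. Writing $A=\bigcup A_j$, we obtain a homomorphism
\[
\theta\colon\pi_1\big(S^3\sm(L\cup A)\big)\to\Phi
\]
which lifts $\rho$ and takes each meridian of $A_j$ to a conjugate of $r_j$.

We may add a split unknot to $A_j$ and send its meridian to any conjugate of $r_j$. As $\rho$ is onto, each generator of $\Phi$ is a product of an element in the image of $\theta$ and finitely many conjugates of the $r_j^{\pm1}$. So after finitely many additions $\theta$ is onto and every $A_j$ is nonempty.

Suppose that $A_j$ has two distinct components, and join them by an arc. The arc lets us base a meridian of each at a common point, and $\theta$ takes these to conjugate elements. Since $\theta$ is onto, we can change the arc by a loop so that the two images are equal. Band the components together along this arc, compatibly with their orientations. Consider the group of the complement of the link together with the band. It surjects onto the old link group, and the new link group is its quotient by the relation equating the two meridians. Thus $\theta$ induces an epimorphism from the new link group, with the same behavior on meridians. Repeat until every $A_j$ is a knot. Then $L\cup A$ has $m+k$ components and its group surjects onto $\Phi$.
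\end{proof}

Assuming Theorem~\ref{thm: parafree}, we can now prove the main result, which we restate.

\begin{repmain}
A link in $S^3$ has vanishing Milnor's invariants if and only if it is a sublink of a homology boundary link.
\end{repmain}

\begin{proof}
One direction was recalled in the introduction. Suppose that $L$ has vanishing Milnor's invariants. By \cite{Mi57}, the longitudes lie in the intersection $\pi_\omega$ of the lower central series of $\pi$, and $\pi/\pi_\omega$ is parafree of rank $m$. It is finitely generated, so Theorem~\ref{thm: parafree} and Proposition~\ref{prop: add components} apply.
\end{proof}

\section{Parafree groups and local quasiconvexity}\label{sect: lq}

Parafree groups of rank at most one are free. For the rest of the paper, $G$ is a finitely generated parafree group of rank $m\ge2$, and $x_1,\dots,x_m\in G$ are the images of a basis of $F$.

The successive quotients of the lower central series of $G$ are finitely generated free abelian groups. We refine it to a central series $G=G_0>G_1>\cdots$ with trivial intersection and with epimorphisms $\psi_i\colon G_i\to\Z$ whose kernels are the $G_{i+1}$. Call $g\in G_i\sm G_{i+1}$ positive if $\psi_i(g)>0$. This defines a total order on $G$ which is invariant under left and right multiplication. Replacing every $\psi_i$ by $-\psi_i$ reverses it.

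\subsection{The Linnell skew field}
Let $\D$ be the Linnell skew field of $\Q G$. For $B\le G$, let $\D_B\subseteq\D$ be the skew field generated by $\Q B$. We use the following standard facts, for which see \cite[Chapter 10]{Lu02}, \cite{JLA20} and \cite{Hu70}.

\begin{enumerate}
\item[(D1)] We have $b_n^{(2)}(B)=\dim_{\D}H_n(B;\D)$. If $H\le G$ has finite index, then $\D=\D_H\otimes_{\Q H}\Q G$.
\item[(D2)] If $B=N\rtimes\langle t\rangle$ with $t$ of infinite order, then $\D_B$ is the left and right Ore field of fractions of the skew Laurent polynomial ring $\D_N[t^{\pm1}]$. So each $y\in\D_B$ has an expansion in $\D_N((t))$, with lowest exponent $\ord y$, and one in $\D_N((t^{-1}))$, with highest exponent $\deg y$. Finitely many elements can be written as $p_jq^{-1}$ with a common denominator $q$.
\item[(D3)] The skew field $\D$ embeds over $\Q G$ in the Malcev--Neumann skew field $\Q((G))$ of series with well ordered support. The same holds for the reverse order.
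\end{enumerate}

A group is \emph{RFRS} if it has a descending chain of finite index normal subgroups $G(i)$, beginning with the whole group and with trivial intersection, such that each map $G(i)\to G(i)/G(i+1)$ factors through $H_1(G(i);\Z)/\text{torsion}$. The next lemma is essentially known; compare \cite{BR15}.

\begin{lemma}\label{lem: betti}
The group $G$ is RFRS, and $b_1^{(2)}(G)\ge m-1$. Every finitely generated noncyclic subgroup $B\le G$ has $b_1^{(2)}(B)>0$. In particular, $G$ contains no mapping torus of an injective endomorphism of a nontrivial finitely generated group.
\end{lemma}

\begin{proof}
Being residually torsion-free nilpotent, $G$ embeds in its pro-$2$ completion, which is free pro-$2$ of rank $m$. Put $G(0)=G$, and let $G(i+1)$ be generated by the squares in $G(i)$. The pro-$2$ completion of $G(i)$ is an open subgroup of that of $G$, hence free. So $H_1(G(i);\Z)$ has no $2$-torsion, and this chain shows that $G$ is RFRS.

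The closure of a finitely generated subgroup $B$ is free pro-$2$, say of rank $r$. If $B\cap G(i)$ has index $n_i$ in $B$, then its closure has rank $1+(r-1)n_i$, and its first Betti number is at least this. For finitely generated groups, $b_1^{(2)}$ is at least the upper limit of the normalized first Betti numbers along such a chain \cite{LO11}. Thus $b_1^{(2)}(B)\ge r-1$. If $B=G$ then $r=m$. Two-generator subgroups of $G$ are free \cite{Ba69}, so a noncyclic $B$ is nonabelian and has $r\ge2$.

Finally, a mapping torus as in the statement is noncyclic and has subgroups of every index with boundedly many generators. So its first $L^2$-Betti number is zero.
\end{proof}

Extend the $x_i$ to a generating set by elements $y_1,\dots,y_k$ of the commutator subgroup. There are relations $y_jc_j^{-1}=1$, with $c_j$ a product of commutators of words in the generators. Let $J$ be the $k\times k$ matrix over $\Z G$ of Fox derivatives of these relations with respect to the $y_l$.

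\begin{lemma}\label{lem: basis}
The matrix $J$ is invertible over $\D$, and $x_1-1,\dots,x_m-1$ form a basis of $\D\otimes_{\Q G}I(G)$. In particular $b_1^{(2)}(G)=m-1$.
\end{lemma}

\begin{proof}
The augmentation of $J$ is the identity. So $J$ is invertible over the local rings $\mathbb F_2[G/G(i)]$, and therefore over the rings $\Q[G/G(i)]$. By L\"uck's approximation theorem \cite[Chapter 13]{Lu02} it is invertible over $\D$. Hence the $x_i-1$ span $\D\otimes I(G)$. This space has dimension $b_1^{(2)}(G)+1\ge m$.
\end{proof}

\subsection{Free kernels}
We use the following special case of \cite[Theorem 5.2]{Ki20}. It comes from applying that theorem to a chain complex with one nonzero differential, and choosing a rational point in the open symmetric set of characters which it provides.

\begin{theorem}[Kielak]\label{thm: Kielak}
Let $J'$ be a square matrix over $\Q G$ which is invertible over $\D$. There are a finite index subgroup $H\le G$ and an epimorphism $\phi\colon H\to\Z$, with kernel $N$ and $\phi(t)=1$, such that the matrix over $\Q H$ obtained from $J'$ by restricting scalars is invertible over both $\Q N((t))$ and $\Q N((t^{-1}))$.
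\end{theorem}

Given $H$, we choose coset representatives and use (D1) to assign coordinates in $\D_H$ to each element of $\D$.

\begin{proposition}\label{prop: free kernel}
Let $\Sigma\subseteq\D$ be finite. There are a finite index subgroup $H\le G$ and an epimorphism $\phi\colon H\to\Z$ such that
\begin{enumerate}
\item $N=\ker\phi$ is a free group, and
\item both expansions of every coordinate of every element of $\Q G\cdot\Sigma$ have coefficients in $\Q N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every element of $\D$ is an entry of the inverse of a matrix over $\Q G$ \cite[\S7.1]{Coh06}. Apply Theorem~\ref{thm: Kielak} to the block sum of $J$ and such matrices for the elements of $\Sigma$. This gives (2).

To prove (1), let $X$ be the Cayley graph of $G$ for the generators $x_i,y_j$. Give an edge starting at $hu$, with $h\in H$ and $u$ a coset representative, the level $\phi(h)$. Then $N$ has finitely many orbits of edges at each level. Our $k$ relations give $1$-cycles in $X$ whose $y$-parts are the rows of $J$. Truncate the inverse of $J$ over $\Q N((t))$ and multiply these cycles by it. For each $y$-edge $f$ we obtain a rational $1$-cycle whose $y$-part is $f$ plus $y$-edges of strictly higher level. So, for some constant $R$, the ends of $f$ are joined by a path made of $x$-edges and of $y$-edges between $1$ and $R$ levels above $f$. Using $\Q N((t^{-1}))$, the same holds with ``below'' in place of ``above''. By induction on the absolute value of the level, the subgraph $X'$ consisting of all $x$-edges and the $y$-edges with level in $[-R,R]$ is connected.

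Lemma~\ref{lem: basis} gives an $H$-equivariant map $d$ from $1$-chains to $\D_H^{m[G:H]}$ which kills cycles and takes orbit representatives of $x$-edges, at level $0$, to the standard basis. Enlarge $R$ so that, for each $y$-edge $f$ of level $l$, the nonzero coordinates of $d(f)$ have order at least $l-R$ and degree at most $l+R$. Applying $d$ to a cycle in $X'$ shows that its $x$-part is supported in levels $[-2R,2R]$. Hence every edge of $X'$ outside these levels separates $X'$.

Collapse the edges of $X'$ with level in $[-2R,2R]$. The result is a tree on which $N$ acts with trivial edge stabilizers. The vertex stabilizers are finitely generated, and are trivial outside finitely many orbits. By Grushko's theorem, $N$ is the free product of a free group and finitely many groups $Q_1,\dots,Q_s$ which are finitely generated, noncyclic and freely indecomposable. By Kurosh's theorem, $t$ permutes the conjugacy classes of the $Q_j$. If $s>0$, then some element of $H\sm N$ normalizes $Q_1$, so $G$ contains $Q_1\rtimes\Z$. This contradicts Lemma~\ref{lem: betti}.
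\end{proof}

A hyperbolic group is \emph{locally quasiconvex} if all its finitely generated subgroups are quasiconvex.

\begin{theorem}[{Linton \cite[Corollary 1.2]{Li25}}]
A finitely generated mapping torus of a free group, of any rank, is hyperbolic and locally quasiconvex if and only if it contains no mapping torus of a nontrivial finitely generated free group.
\end{theorem}

By Lemma~\ref{lem: betti} this applies to $H$. Both properties pass to finite index overgroups, so we obtain the following.

\begin{corollary}\label{cor: lq}
The group $G$ is hyperbolic and locally quasiconvex.
\end{corollary}

Thus every finitely generated $B\le G$ is hyperbolic and undistorted. If $B$ acts freely and cocompactly on a connected graph, then any set of vertices consisting of finitely many orbits of a finitely generated subgroup is quasiconvex. We use this without further comment.

\section{Closed sets and their stabilizers}\label{sect: closed}

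In this section we study the $B$-sets which embed in affine spaces over a skew field. For $B\le G$ and a nonempty $B$-set $V$, put
\[
U(V)=\D_B\otimes_{\Q B}I(V).
\]
We write $v-u$ both for an element of $I(V)$ and for its image in $U(V)$.

\begin{definition}
The $B$-set $V$ is \emph{closed} if $v-u\neq0$ in $U(V)$ whenever $u\ne v$.
\end{definition}

Equivalently, some $\Q B$-linear map from $I(V)$ to a $\D_B$-vector space kills no such difference. So closedness passes to subgroups and to invariant subsets. The $G$-set $G$ is closed, since $I(G)\subseteq\D$. In a closed set, an element $g\ne1$ fixes at most one point, because $g-1$ is invertible.

Choose $v_0\in V$, and let $A(V)$ be the set $U(V)$ with the affine action $y\mapsto gy+(gv_0-v_0)$. If $V$ is closed, then $v\mapsto v-v_0$ identifies it with an invariant subset of $A(V)$. Every invariant subset of $A(V)$ is closed.

We need the following case of the Almost Stability Theorem \cite[Theorem III.8.5]{DD89}.

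\begin{theorem}[Dicks--Dunwoody]\label{thm: AST}
Let a torsion-free group $N$ act affinely on a free $\Q N$-module $W$, with linear part the module action. Then $W$ is the vertex set of an $N$-tree with trivial edge stabilizers. In particular, $I(W)$ is a free $\Q N$-module.
\end{theorem}

The last paragraph of the next proof uses an argument of Jaikin-Zapirain--Linton \cite{JL25}.

\begin{proposition}\label{prop: closed}
Let $B\le G$ and let $V$ be a closed $B$-set. Then $\Tor_1^{\Q B}(\D_B,I(V))=0$. If $B$ is finitely generated, then so is every stabilizer $B_v$.
\end{proposition}

\begin{proof}
Since $\D$ is free over $\D_B$, we may use either as coefficients. As $\Tor$ commutes with direct limits, we may assume that $B$ is finitely generated and that $V$ has finitely many orbits. Then $I(V)$ is finitely generated. Choose a basis of $U(V)$, and apply Proposition~\ref{prop: free kernel} to the coordinates of a finite generating set of $I(V)$. Put $B'=B\cap H$ and $N'=B\cap N$. We obtain a $\Q B'$-linear map $I(V)\to\D_H^n$ which kills no difference of distinct points. Its image lies in a finitely generated $\Q H$-module, and all expansions have coefficients in $\Q N$.

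Let $q$ be a common denominator for generators of this module, and put $C=\deg q-\ord q$. Every nonzero coordinate $y$ of an element of the image satisfies $\ord y-\deg y\le C$. Record the coefficients of $t^j$ with $j<0$ in the expansion in $t$, and those of $t^j$ with $j\ge-C$ in the expansion in $t^{-1}$. Only finitely many of these are nonzero, and they all vanish only if $y=0$. Thus $V$ embeds equivariantly in a free $\Q N'$-module with an affine action. By Theorem~\ref{thm: AST}, $I(V)$ is a submodule of a free $\Q N'$-module. As $N'$ is a free group, $I(V)$ is projective over $\Q N'$.

The quotient $B'/N'$ is trivial or infinite cyclic. Hence $I(V)$ has projective dimension at most one over $\Q B'$. By (D2), $\D_{B'}$ is flat over $\D_{N'}\otimes_{\Q N'}\Q B'$, so $\Tor_1^{\Q B'}(\D,I(V))=0$. The transfer gives the same conclusion for $B$.

Let $Q$ be the kernel of a surjection from a finitely generated free $\Q B'$-module onto $I(V)$. Then $Q$ is projective and $\D\otimes Q$ is finite dimensional. Write $Q$ as a summand of a free module. Finite dimensionality forces $Q$ to involve only finitely many coordinates, so $Q$ is finitely generated. Therefore $I(V)$ is finitely presented over $\Q B'$, and so are $\Q V$ and its summands $\Q[B'/B'_v]$. It follows that $B'_v$, and hence $B_v$, is finitely generated.
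\end{proof}

\begin{corollary}\label{cor: cyclic}
Let $B$ be finitely generated and $V$ closed. The stabilizer of any $p\in A(V)\sm V$ is cyclic.
\end{corollary}

\begin{proof}
The set $V'=V\sqcup Bp$ is closed, and $I(V')/I(V)=\Q[B/B_p]$. By Proposition~\ref{prop: closed}, $B_p$ is finitely generated and there is an exact sequence
\[
0\to H_1(B_p;\D_B)\to U(V)\to U(V').
\]
The inclusion $V'\subseteq A(V)$ gives a left inverse to the last map. So $b_1^{(2)}(B_p)=0$, and Lemma~\ref{lem: betti} applies.
\end{proof}

\section{Quasiconvexity of balls}\label{sect: balls}

Throughout this section $B\le G$ is finitely generated, and $V$ is a closed $B$-set with finitely many orbits. We define an ultrametric on $V$ and prove that its balls are uniformly quasiconvex.

\subsection{Bases and balls}
A \emph{basis} for $V$ is an invariant set $E$ of ordered pairs $(u,v)$ such that the differences $v-u$, for one pair from each orbit, form a basis of $U(V)$. The action on $E$ is then free. Expanding coordinates by (D3), we write each element of $U(V)$ as a formal sum $\sum_{e\in E}c_e\,e$ with $c_e\in\Q$, which we call its \emph{expansion}.

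Let $h\colon E\to G$ be an equivariant map, called a \emph{height function}. The heights occurring in an expansion form a well ordered set. For $a\in G$, declare $u$ and $v$ equivalent if the expansion of $v-u$ involves only pairs of height at least $a$. The equivalence classes are the \emph{balls of radius $a$}. An element $g\in B$ takes balls of radius $a$ to balls of radius $ga$.

A \emph{model} for $V$ is a connected graph $X$ with a free cocompact $B$-action and an equivariant surjection from its vertex set to $V$. We write $X(\alpha)$ for the preimage of a point or subset $\alpha$ of $V$. A family of subsets $\alpha$ is \emph{uniformly quasiconvex} if the $X(\alpha)$ are all $\kappa$-quasiconvex for a single $\kappa$. This does not depend on the model, since any two models admit equivariant maps over $V$ between their vertex sets, and these are quasi-isometries. By Proposition~\ref{prop: closed}, the points of $V$ are uniformly quasiconvex.

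\begin{theorem}\label{thm: balls}
For any basis and any height function, the balls in $V$ are uniformly quasiconvex.
\end{theorem}

We argue by induction along the series $G_i$. Say that $E$ has \emph{depth at most $r$} if the expansion of every difference $v-u$ involves only finitely many pairs from each orbit of $B\cap G_r$. Series of this kind are also used in \cite{FK24}.

\begin{lemma}\label{lem: depth}
Every basis has finite depth.
\end{lemma}

\begin{proof}
The series in $\Q((G))$ whose support meets each coset of $G_r$ in a finite set form a subring $R_r$. Given $0\ne y\in R_r$, choose $s\ge r$ so that the finitely many elements of its support in the lowest coset of $G_r$ are distinct modulo $G_s$. Then $y=\lambda g(1-z)$, where $\lambda\in\Q^\times$, $g\in G$, and $z\in R_s$ is supported on positive cosets of $G_s$. The geometric series in $z$ shows that $y^{-1}\in R_s$. Thus $\bigcup R_r$ is a skew field, and so contains $\D$. Since $I(V)$ is finitely generated, the lemma follows.
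\end{proof}

\subsection{A combination lemma}
Suppose that $B$ acts cocompactly on a tree $T$ with finitely generated edge stabilizers. Let $X$ be a model, and let $\pi\colon X\to T$ be an equivariant map taking vertices to vertices and each edge to an edge or a vertex. An edge $\epsilon$ of $T$ is a \emph{gap} of a set $S$ of vertices of $X$ if it separates two points of $\pi(S)$, but is not the image of an edge with both ends in $S$.

\begin{lemma}\label{lem: combination}
Let $T'$ be obtained from $T$ by collapsing any set of edges. For a vertex $u$ of $T'$, let $X_u$ be the set of vertices of $X$ over $u$. For every $\kappa$ there is a $\kappa'$ with the following property. If no edge of $T'$ is a gap of $S$, and every $S\cap X_u$ is $\kappa$-quasiconvex, then $S$ is $\kappa'$-quasiconvex.
\end{lemma}

\begin{proof}
The ends of the edges of $X$ over an edge $\epsilon$ of $T$ form finitely many $B_\epsilon$-orbits, so these sets are uniformly quasiconvex. A geodesic whose image crosses $\epsilon$ and comes back therefore goes only a bounded distance beyond $\epsilon$. So there is an $R$ such that the image of any geodesic of $X$ lies within $R$ of the tree geodesic with the same ends. This holds in $T$, and hence in $T'$.

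Let $g,g'\in S$, and let $u_0,\dots,u_n$ be the geodesic in $T'$ between their images. Since there are no gaps, there are $s_j,s_j'\in S\cap X_{u_j}$ with $s_0=g$, $s_n'=g'$, and $s'_{j-1}$ adjacent to $s_j$. Let $z$ be a vertex on a geodesic $[g,g']$, with image within $R$ of $u_j$. Let $\delta$ be an integer such that triangles in $X$ are $\delta$-thin, and put
\[
M=2R+2\delta+1,\qquad j_-=\max(0,j-M),\qquad j_+=\min(n,j+M).
\]
Each of $[g,s_{j_-}]$ and $[s'_{j_+},g']$ is either a point or, as its image in $T'$ shows, more than $2\delta$ away from $z$. So $z$ is within $2\delta$ of $[s_{j_-},s'_{j_+}]$. This geodesic lies in a uniform neighborhood of the broken geodesic through $s_{j_-},s'_{j_-},\dots,s_{j_+},s'_{j_+}$, which has at most $4M+1$ segments. Each segment stays within $\kappa+1$ of $S$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm: balls}}
Fix $r$. We prove by downward induction on $i\le r$ that the theorem holds whenever $B\le G_i$, $h(E)\subseteq G_i$, and $E$ has depth at most $r$. By Lemma~\ref{lem: depth}, the case $i=0$ is the theorem.

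Suppose first that $i=r$. Expansions of differences are finite, and define a map $c\colon I(V)\to\Q E$ which is left inverse to the boundary map $\partial\colon\Q E\to I(V)$. Since $\D_B\otimes\partial$ is an isomorphism, $\D_B\otimes\ker c=0$. On the other hand, $c$ embeds $V$ in $\Q E$ with an affine action, so by Theorem~\ref{thm: AST} the module $I(V)$ embeds in a free module. If $\ker c$ were nonzero, it would have a nonzero map to $\Q B\subseteq\D_B$. Hence $\partial$ is an isomorphism, which says that $E$ is the edge set of a tree with vertex set $V$. The expansion of $v-u$ is the path from $u$ to $v$, so balls are subtrees. Subdivide a model so that it maps to this tree as in Lemma~\ref{lem: combination}. Preimages of subtrees have no gaps, and the lemma applies.

Now let $i<r$. Put $N=B\cap G_{i+1}$ and $\K=\D_N$. If $B\neq N$, let $t\in B$ be a positive element generating $B/N$. The \emph{level} of $e\in E$ is $\psi_i(h(e))$, and the level of an element of $U(V)$ is the least level in its expansion. By (D2), the part of an expansion in any one level is a $\K$-linear combination of pairs of that level. Multiplication by a nonzero element of $\K$ preserves levels.

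A ball with radius outside $G_i$ is a point or all of $V$. If $B=N$, the same holds for all but finitely many values of $\psi_i$ on the radius. If $B\ne N$, translation by powers of $t$ reduces us to finitely many values. So it is enough to treat one value. After multiplying $h$ on the right by a constant, we need only consider radii in $G_{i+1}$.

Write $u\approx_jv$ if $v-u$ has level at least $j$. We call the classes of $\approx_0$ \emph{large} and those of $\approx_1$ \emph{small}. Each ball under consideration is a union of small classes inside one large class. The terms of level less than $j$ show that $V/{\approx_j}$ is a closed $N$-set.

\medskip\noindent\emph{Step 1: Linear algebra.}
Let $\U=\K\otimes_{\Q N}I(V)$, and let $\M_j=\bigoplus_\beta I(\beta)\subseteq I(V)$, where $\beta$ runs over the classes of $\approx_j$. The quotient $I(V)/\M_j$ is $I(V/{\approx_j})$. So by Proposition~\ref{prop: closed}, $\K\otimes_{\Q N}\M_j$ embeds in $\U$. Call its image $\N_j$.

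Let $\K E\subseteq\U$ be the span of $E$. If $B=N$ then $\K E=\U$. Otherwise $\U/\K E$ is a finitely generated torsion module over $\K[t^{\pm1}]$, so it is finite dimensional over $\K$. The images of the $\N_j$ in $\U/\K E$ decrease with $j$. Multiplication by $t$ shows that their dimensions are periodic in $j$, so these images are all equal. Moreover, $\N_j\cap\K E$ is the span of the pairs in $E$ of level at least $j$. This has two consequences.
\begin{enumerate}
\item[(a)] Representatives for the $N$-orbits of pairs in $E$ of level $0$ form a basis of $\N_0/\N_1$. The coordinates in this basis are given by the level $0$ part of the expansion.
\item[(b)] There is a finite set $\mathcal P$ of pairs $u\approx_1v$ such that, for $j=0,1$, the space $\N_j$ is spanned by $\mathcal P$ and the pairs in $E$ of level at least $j$.
\end{enumerate}

\medskip\noindent\emph{Step 2: A tree.}
If $B=N$, let $T$ be a point, and pass to Step 4 after choosing the model described below. Otherwise, since $B$ is finitely presented, it is an HNN extension with stable letter $t$ whose base and associated subgroups are finitely generated and lie in $N$ \cite{BS78}. Let $T$ be its Bass--Serre tree. The vertices of $T$ have integer \emph{altitudes}, which are preserved by $N$, raised by one by $t$, and differ by one along each edge. Edge stabilizers are quasiconvex, so they have finite height \cite{GMRS98}. That is, there is a $k_0$ such that no nontrivial element of $B$ fixes $k_0$ distinct edges.

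Choose a model $X$ in which each $X(v)$ spans a connected subgraph, and in which each pair in $E\cup\mathcal P$ is the image of an edge. This is possible because the $B_v$ are finitely generated. For $e\in E$, fix such an edge equivariantly. Choose an equivariant map from the vertices of $X$ to those of $T$, and subdivide $X$ so that it extends to a map $\pi$ as in Lemma~\ref{lem: combination}. Send the new vertices of a subdivided edge to the same point of $V$ as its initial vertex, so that the properties above persist. Write $X_P$ for the set of vertices over a subset $P$ of $T$.

Vertex stabilizers of $T$ are finitely generated subgroups of $N$. So there is a finite set $Y\subseteq U(V)$ such that, for $u$ of altitude $n$, the $\K$-span of $t^nY$ contains the differences between points of $X_u$ and the differences along edges leaving $X_u$. For an integer $n_0>0$, call a component of the subforest of altitudes at least $n_0$ \emph{high}, and a component of the subforest of altitudes at most $-n_0$ \emph{low}. Let $W_P\subseteq U(V)$ be the $\K$-span of the differences between points of $X_P$. For $n_0$ large we have the following.
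\begin{enumerate}
\item[(c)] If $P$ is high, then $X_P$ lies over a single small class.
\item[(d)] If $P$ is low, then every nonzero element of $W_P$ has negative level. In particular, a large class has at most one point $v$ for which $X(v)$ meets $X_P$.
\end{enumerate}
Indeed, for $P$ high, $W_P$ lies in the span of the $t^nY$ with $n\ge n_0$, which gives (c). For (d), let $q$ be a common denominator for the coordinates of $Y$. Each coordinate of an element of $W_P$ has the form $pq^{-1}$ with $\deg p\le C-n_0$, where $C$ depends only on $Y$. If it is nonzero, its order is at most $C-n_0-\ord q$.

\medskip\noindent\emph{Step 3: Gaps have bounded altitude.}
Let $\beta$ be a large or small class, and put $S=X(\beta)$. We first claim that \emph{every gap $\epsilon$ of $S$ is fixed by a nontrivial element of $N_\beta$.}

Suppose not. For $u,v\in\beta$, choose points of $X(u)$ and $X(v)$, and take the signed sum of the edges in the orbit $N_\beta\epsilon$ on the path between their images in $T$. This does not depend on the choices, since $X(u)$ and $X(v)$ are connected by edges within $S$. It defines a nonzero $\Q N_\beta$-linear map $I(\beta)\to\Q N_\beta\subseteq\K$, which vanishes on the differences along edges with both ends in $S$. But $\K\otimes_{\Q N_\beta}I(\beta)$ is a direct summand of $\N_0$ or $\N_1$, and by (b) these differences span it. This contradiction proves the claim.

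No gap lies in a high component $P$. For otherwise, by (c), the edges of $X$ over it lie over a class $\beta'$ of the same relation, and $\beta'\ne\beta$. A nontrivial element of $N_\beta$ fixing the gap would fix both $\beta$ and $\beta'$, which is impossible in a closed set.

Next suppose that $\epsilon$ is a gap with both ends at altitude at most $-n_0-2k_0-3$, and let $P$ be the low component containing it. By (d), $S\cap X_P$ lies in a single $X(v)\subseteq S$, and $\pi(X(v))$ lies on one side of $\epsilon$. So there is a side of $\epsilon$, which we call the far side, such that no point of $S$ maps to the part of $P$ on the far side. Some point of $S$ does map to the far side, necessarily outside $P$. Let $\gamma$ be the part in $P$ of the path from $\epsilon$ to the image of this point. Then $\gamma$ has at least $2k_0+3$ edges, and every one of them is a gap.

By the claim, each edge of $\gamma$ is fixed by some $g\in N_\beta\sm\{1\}$. We show that all these elements fix the same point of $A(V)$. The unique fixed point of $g$ is
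\[
p_g=y+(1-g)^{-1}(gy-y)
\]
for any $y\in A(V)$. Take $y$ to be the image of a point of $X_P$. Since $g$ preserves $P$, we get $p_g\in y+W_P$. Next take $y\in\beta$. Since $g$ preserves $\beta$, the difference $p_g-y$ has level at least $0$, and at least $1$ if $\beta$ is small. By (d), $p=p_g$ is independent of $g$, and if $p\in V$ then $p\in\beta$.

If $p\notin V$, then $B_p$ is cyclic by Corollary~\ref{cor: cyclic}. So the elements $g$ have a common nontrivial power, which fixes all of $\gamma$. This contradicts the choice of $k_0$. If $p\in V$, take the edge $\epsilon'$ of $\gamma$ at distance $k_0+1$ from $\epsilon$, and an element $g$ as above which fixes it. Since $g$ preserves the subtree spanned by $\pi(X(p))$, it fixes the path from $\epsilon'$ to this subtree. That path has fewer than $k_0$ edges. Hence a point of $X(p)\subseteq S$ maps into $P$ on the far side, which is again a contradiction.

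\medskip\noindent\emph{Step 4: Blocks.}
Choose $n_1>n_0+2k_0+3$ so large that the edges of $X$ chosen for the pairs in $E$ of level $0$ have ends at altitudes in $(-n_1,n_1)$. Let $T'$ be obtained from $T$ by collapsing every edge with an end in this range, and call the resulting vertices \emph{central}. If $T$ is a point, let it be central. There are finitely many $N$-orbits of central vertices $u$, and each stabilizer $N_u$ is finitely generated and has finitely many orbits on $X_u$. By Step 3, no edge of $T'$ is a gap for the preimage of a large or small class. So each such preimage maps onto the vertex set of a subtree of $T'$, which we call the \emph{support} of the class.

A \emph{block} is a pair $(u,\beta)$, where $\beta$ is a large class and $u$ is a central vertex in its support. There are finitely many $N$-orbits of blocks. To a block we associate
\begin{itemize}
\item the group $B'=N_u\cap N_\beta$,
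\item the set $V'$ of small classes in $\beta$ whose support contains $u$, and
\item the set $E'$ of pairs in $E$ of level $0$ whose chosen edges have ends in $X_u\cap X(\beta)$.
\end{itemize}
The group $B'$ is finitely generated, by Proposition~\ref{prop: closed} applied to $N_u$ acting on $V/{\approx_0}$. It has finitely many orbits on $X_u\cap X(\beta)$, which maps onto the closed $B'$-set $V'$.

Fix a large class $\beta$, and let $\bar\beta$ be the set of small classes in it. By (c) and (d), each edge and each noncentral vertex of the support of $\beta$ belongs to the support of exactly one element of $\bar\beta$. Thus the support of $\beta$ is a union of subtrees which meet only at central vertices. Form the bipartite graph $\Theta$ which joins each block $(u,\beta)$ to the elements of its set $V'$. It follows that $\Theta$ is a tree, and so $I(\bar\beta)$ is the direct sum of the modules $I(V')$ over these blocks.

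Since $\M_0/\M_1=\bigoplus_\beta I(\bar\beta)$, tensoring with $\K$ gives
\[
\N_0/\N_1\cong\bigoplus\K\otimes_{\D_{B'}}U(V'),
\]
with one summand for each $N$-orbit of blocks. Each element of the basis in (a) lies in the summand of its own block. Therefore $E'$ is a basis for $V'$, and the expansion in $E'$ of a difference of two small classes is the level $0$ part of its expansion in $E$. In particular $E'$ has depth at most $r$. Also $B'\le G_{i+1}$ and $h(E')\subseteq G_{i+1}$. By induction, the balls in $V'$ are uniformly quasiconvex.

\medskip\noindent\emph{Step 5: Conclusion.}
Let $\alpha$ be a ball with radius $a\in G_{i+1}$, contained in the large class $\beta$. Given two small classes in $\alpha$, let $\beta_0,\dots,\beta_n$ be the small classes on the path between them in $\Theta$. The level $0$ parts of the differences $\beta_j-\beta_{j-1}$ come from different blocks, so they involve disjoint subsets of $E$. Their sum involves only heights at least $a$, so the same is true of each of them. Hence every $\beta_j$ lies in $\alpha$. The supports of consecutive $\beta_j$ meet, so no edge of $T'$ is a gap of $X(\alpha)$.

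If $u$ is central, then $X(\alpha)\cap X_u$ is empty or is the preimage of a ball in $V'$. These sets are uniformly quasiconvex in $X$, by Step 4 and because the groups $B'$ are undistorted and come from finitely many orbits of blocks. If $u$ is not central, then by (c) and (d) the set $X(\alpha)\cap X_u$ is empty, is $X_u$, or has the form $X(v)\cap X_u$. The last kind consists of finitely many orbits of $B_u\cap B_v$, which is finitely generated by Proposition~\ref{prop: closed}. There are finitely many such sets up to the action of $B$, so they too are uniformly quasiconvex. Lemma~\ref{lem: combination} completes the induction, and with it the proof of Theorem~\ref{thm: balls}.\qed

\section{Two opposite orders: The proof of Theorem~\ref{thm: parafree}}\label{sect: presentation}

By Lemma~\ref{lem: basis}, the pairs $(g,gx_j)$ form a basis for the closed $G$-set $G$. Give $(g,gx_j)$ the height $g$. For $p\ne p'$ in $G$, let $\nu(p,p')\in G$ be the least height in the expansion of $p'-p$, and put $\nu(p,p)=\infty$. Using the reverse order, we get a second expansion. Let $\nu'(p,p')$ be the greatest height in it, with respect to the original order, and put $\nu'(p,p)=-\infty$. Both functions are equivariant. The conditions $\nu\ge a$ and $\nu'\le b$ define equivalence relations on $G$, and by Theorem~\ref{thm: balls} all their classes are $\kappa$-quasiconvex in a fixed Cayley graph, for some integer $\kappa$.

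Let $d$ be the metric of this Cayley graph, let $\delta\ge1$ be an integer such that its triangles are $\delta$-thin, and put $D=2\kappa+2\delta$. Let $X$ be the graph whose vertices are the pairs $(p,q)\in G\times G$ with $d(p,q)\le D$. Two distinct vertices $(p,q)$ and $(p',q')$ span an edge $e$ if $d(p,p')\le4D+2$, and we put
\[
a(e)=\nu(p,p'),\qquad b(e)=\nu'(q,q').
\]
The graph $X$ is connected, and $G$ acts on it freely and cocompactly.

A \emph{window} is a pair $w=(a,b)$ with $a\in G\cup\{\infty\}$ and $b\in G\cup\{-\infty\}$, not both infinite. The group $G$ acts freely on windows. Let $X_w$ be the subgraph consisting of all vertices and of the edges with $a(e)\ge a$ and $b(e)\le b$. If $a$ or $b$ is infinite, then the components of $X_w$ are finite. Say that $(a',b')$ is \emph{smaller} than $(a,b)$ if they are distinct, $a'\ge a$ and $b'\le b$. The window of a nonconstant edge loop is $(\min a(e),\max b(e))$, taken over its edges.

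\begin{lemma}\label{lem: short}
There is an $\ell$ such that, for every window $w$, each loop in $X_w$ is homotopic in $X_w$ to a product of conjugates of loops of length at most $\ell$.
\end{lemma}

\begin{proof}
Let $S$ and $S'$ be classes of the relations $\nu\ge a$ and $\nu'\le b$. The graph $X_w$ is the disjoint union of the full subgraphs $X(S,S')$ on the vertices $(p,q)$ with $p\in S$ and $q\in S'$. Take two such vertices $(p,q)$ and $(p',q')$, and a geodesic $z_0,\dots,z_n$ from $p$ to $p'$. If $D+2\delta<j<n-D-2\delta$, then $z_j$ is within $2\delta$ of a geodesic from $q$ to $q'$. So there are $p_j\in S$ within $\kappa$ of $z_j$, and $q_j\in S'$ within $\kappa+2\delta$ of $z_j$. The pairs $(p_j,q_j)$ are vertices of $X(S,S')$, and they give a path of length at most $n+1$ between our two vertices.

Thus each nonempty $X(S,S')$ is connected, and the first coordinate embeds it quasi-isometrically in $G$ with uniform constants. These graphs are therefore uniformly hyperbolic. In a hyperbolic graph, the fundamental group is normally generated by loops whose length is bounded in terms of the hyperbolicity constant \cite[Chapter III.H]{BH99}.
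\end{proof}

We call loops of length at most $\ell$ \emph{short}. We are ready to prove Theorem~\ref{thm: parafree}, which we restate.

\begin{repgroup}
Every finitely generated parafree group of rank $m$ has an aspherical presentation with $m+k$ generators and $k$ relators, for some $k\ge 0$.
\end{repgroup}

\begin{proof}
For a window $w=(a,b)$, let $X_w^-\subseteq X_w$ consist of all vertices and the edges with $a(e)>a$. Let $X_w^+\subseteq X_w$ consist of all vertices and the edges with $b(e)<b$. Choose a maximal forest in $X_w^-\cap X_w^+$, and extend it to maximal forests $F^\pm$ in $X_w^\pm$. Let $Y_w$ be the union of $F^-$, $F^+$, and the edges of $X_w$ lying in neither $X_w^-$ nor $X_w^+$. There is a retraction $X_w\to Y_w$ which takes $X_w^\pm$ to $F^\pm$. It shows that
\begin{equation}\label{eqn: independent}
H_1(Y_w)\cap\big(H_1(X_w^-)+H_1(X_w^+)\big)=0,
\end{equation}
and that every loop in $X_w$ is homotopic in $X_w$ to a product of conjugates of loops in $Y_w$, $X_w^-$ and $X_w^+$.

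Choose loops forming a free basis for the fundamental group of each component of $Y_w$. Make these choices for one window in each orbit, and extend them equivariantly. Attach a $2$-cell to $X$ along each chosen loop, for every window. The result is a $2$-complex $Z$ with a free $G$-action. We claim that $Z$ is contractible.

\emph{The group $H_2(Z)$ is zero.} Otherwise there is a finite nonempty relation $\sum_wz_w=0$ with $0\ne z_w\in H_1(Y_w)$. Among the windows which occur, choose $w=(a,b)$ with $a$ least and, subject to this, $b$ greatest. Then $z_w=z'+z''$, where $z'$ is a cycle using only edges with $a(e)>a$, and $z''\in H_1(X_w^+)$. Since $z'=z_w-z''$, it uses only edges with $b(e)\le b$. So $z'\in H_1(X_w^-)$, contrary to \eqref{eqn: independent}.

\emph{The complex $Z$ is simply connected.} Every loop in $X$ lies in some $X_w$. So by Lemma~\ref{lem: short} it suffices to show that short loops are nullhomotopic in $Z$. Suppose that a short loop $\gamma_0$, with window $w_0$, is not. Loops in $Y_{w_0}$ are nullhomotopic in $Z$, so some loop in $X_{w_0}^-$ or $X_{w_0}^+$ is essential in $Z$. This loop has a smaller window. Applying Lemma~\ref{lem: short} in that window gives a short essential loop $\gamma_1$, whose window $w_1$ is smaller than $w_0$ and which lies in the same component of $X_{w_0}$ as $\gamma_0$. Continuing, we get short loops $\gamma_0,\gamma_1,\dots$ with strictly decreasing windows $w_0,w_1,\dots$.

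If some $w_j$ has an infinite coordinate, then all later loops lie in one finite component of $X_{w_j}$. This is impossible, since they are distinct and short. So every $w_j$ lies in $G\times G$. There are finitely many orbits of short loops, so $\gamma_l=g\gamma_j$ for some $j<l$ and $g\in G$. Writing $w_j=(a,b)$, we have $ga\ge a$ and $gb\le b$. As the order is invariant under right multiplication, $g\ge1$ and $g\le 1$. Thus $w_l=w_j$, a contradiction.

This proves the claim. Finitely many orbits of $2$-cells of $Z$ suffice to kill the short loops. Together with $X$ they form a simply connected subcomplex with $H_2=0$, which is again contractible. Its quotient by $G$ is a finite aspherical $2$-complex with fundamental group $G$. By Proposition~\ref{prop: closed} we have
\[
H_2(G;\D)=\Tor_1^{\Q G}(\D,I(G))=0,
\]
and $b_1^{(2)}(G)=m-1$ by Lemma~\ref{lem: basis}. So this complex has Euler characteristic $1-m$. Collapsing a maximal tree gives the required presentation.
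\end{proof}

\begin{thebibliography}{BBMN26}

\bibitem[Ba69]{Ba69} G. Baumslag, \emph{Groups with the same lower central sequence as a relatively free group. II. Properties}, Trans. Amer. Math. Soc. \textbf{142} (1969), 507--538.

\bibitem[BBMN26]{BBMN26} L. Bartholdi, M. R. Bridson, R. Mikhailov, and J. Nicholson, \emph{Two-generator presentations with a relation gap}, arXiv:2610.23637.

\bibitem[BH99]{BH99} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BR15]{BR15} M. R. Bridson and A. W. Reid, \emph{Nilpotent completions of groups, Grothendieck pairs, and four problems of Baumslag}, Int. Math. Res. Not. (2015), 2111--2140.

\bibitem[BS78]{BS78} R. Bieri and R. Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. \textbf{53} (1978), 258--278.

\bibitem[Ca75]{Ca75} A. J. Casson, \emph{Link cobordism and Milnor's invariant}, Bull. London Math. Soc. \textbf{7} (1975), 39--40.

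\bibitem[Co87]{Co87} T. D. Cochran, \emph{Link concordance invariants and homotopy theory}, Invent. Math. \textbf{90} (1987), 635--645.

\bibitem[CO93]{CO93} T. D. Cochran and K. E. Orr, \emph{Not all links are concordant to boundary links}, Ann. of Math. (2) \textbf{138} (1993), 519--554.

\bibitem[Coh06]{Coh06} P. M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem[DD89]{DD89} W. Dicks and M. J. Dunwoody, \emph{Groups acting on graphs}, Cambridge University Press, 1989.

\bibitem[DHP23]{DHP23} C. W. Davis, S. Harvey, and J. Park, \emph{Concordance to boundary links and the solvable filtration}, arXiv:2305.11268.

\bibitem[Fi24]{Fi24} S. P. Fisher, \emph{On the cohomological dimension of kernels of maps to $\Z$}, preprint, 2024.

\bibitem[FK24]{FK24} S. P. Fisher and K. Klinge, \emph{Dimension drop in residual chains}, preprint, 2024.

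\bibitem[FLS26]{FLS26} S. P. Fisher, M. Linton, and P. S\'anchez-Peralta, \emph{Coherent RFRS groups}, arXiv:2603.16763.

\bibitem[GMRS98]{GMRS98} R. Gitik, M. Mitra, E. Rips, and M. Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. \textbf{350} (1998), 321--329.

\bibitem[Hu70]{Hu70} I. Hughes, \emph{Division rings of fractions for group rings}, Comm. Pure Appl. Math. \textbf{23} (1970), 181--188.

\bibitem[JL25]{JL25} A. Jaikin-Zapirain and M. Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. (2) \textbf{201} (2025).

\bibitem[JLA20]{JLA20} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020), 1741--1793.

\bibitem[Ki20]{Ki20} D. Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020), 451--486.

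\bibitem[KL24]{KL24} D. Kielak and M. Linton, \emph{Virtually free-by-cyclic groups}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[Le89]{Le89} J. P. Levine, \emph{Link concordance and algebraic closure. II}, Invent. Math. \textbf{96} (1989), 571--592.

\bibitem[Li25]{Li25} M. Linton, \emph{The geometry of subgroups of mapping tori of free groups}, arXiv:2510.03145.

\bibitem[Liv90]{Liv90} C. Livingston, \emph{Links not concordant to boundary links}, Proc. Amer. Math. Soc. \textbf{110} (1990), 1129--1131.

\bibitem[LO11]{LO11} W. L\"uck and D. Osin, \emph{Approximating the first $L^2$-Betti number of residually finite groups}, J. Topol. Anal. \textbf{3} (2011), 153--160.

\bibitem[Lu02]{Lu02} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Mi57]{Mi57} J. Milnor, \emph{Isotopy of links}, in Algebraic geometry and topology, Princeton University Press, 1957, 280--306.

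\bibitem[OAI26]{OAI26} OpenAI, \emph{A finitely generated counterexample to the Eilenberg--Ganea conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[PT11]{PT11} J. Peterson and A. Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185} (2011), 561--592.

\bibitem[Sm66]{Sm66} N. Smythe, \emph{Boundary links}, in Topology Seminar, Wisconsin, 1965, Ann. of Math. Studies 60, Princeton University Press, 1966, 69--72.

\bibitem[St65]{St65} J. Stallings, \emph{Homology and central series of groups}, J. Algebra \textbf{2} (1965), 170--181.

\end{thebibliography}

\end{document}
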